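\documentclass[a4paper]{amsart}
\usepackage{a4wide,amssymb,amsmath}
\allowdisplaybreaks

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title[Two-Sided Curvature Bounds up to the Boundary]
{Two-Sided Curvature Bounds up to the Boundary:\\
Doubles and Convex Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{bounded curvature, manifolds with boundary, Alexandrov spaces,
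extension of metrics, connections with torsion, compactness}

\begin{document}

\begin{abstract}
We show that the metric of a complete Riemannian $n$-manifold with boundary,
with $|\sec|\leq1$ and second fundamental form greater than $-1$,
extends to a complete metric on the double with $|\sec|\leq C(n)$.
No upper bound on the second fundamental form and no injectivity radius bound is needed.
As a consequence, every complete finite-dimensional Alexandrov space with two-sided curvature bounds
is a convex subset of a $C^{1,\alpha}$ Riemannian manifold of bounded curvature without boundary.
This carries the theorem of Berestovskii and Nikolaev up to the boundary.
We also obtain compactness and diffeomorphism finiteness
under a one-sided bound on the second fundamental form.
\end{abstract}

\maketitle
\setcounter{tocdepth}{3}
\tableofcontents

\section{Introduction}

In this paper we extend spaces with \emph{two-sided curvature bounds} across their boundaries.
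We begin with a complete Riemannian $n$-manifold $(M,g)$ whose sectional curvature
and boundary shape operator $S$ satisfy
\begin{equation}\label{class}
|\sec|\leq1,\qquad S>-1.
\end{equation}
Theorem \ref{theo:double} provides a complete smooth metric $G$ on the \emph{double}
$$N=M\cup\big(\p M\times[0,2]\big)\cup M',$$
where $M'$ is a second copy of $M$, such that
\begin{equation}\label{ext}
G|_{M}=g,\qquad|\sec_{G}|\leq C(n),\qquad\dist_{G}(M,M')\geq2.
\end{equation}
The manifold $M$ may be thin or collapsed, its boundary may be arbitrarily close to having
convex corners, and no derivative of the curvature is assumed to be bounded.

This uniformity allows us to determine the structure of the \emph{spaces of bounded curvature}
in the sense of Alexandrov. By the theorem of Berestovskii and Nikolaev, such a space $X$ is a
$C^{1,\alpha}$ Riemannian manifold if its geodesics can be extended.
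Convex subsets of such manifolds are the obvious examples in which geodesics cannot be extended,
and the question is whether there are others. Theorem \ref{theo:embed} shows that there are none.
For every complete $n$-dimensional $X$ with curvature between $-1$ and $1$ we find $1$-Lipschitz maps
$$X\xrightarrow{\ \iota\ }N\xrightarrow{\ P\ }X,\qquad P\circ\iota=\id_{X},$$
where $N$ is a complete $C^{1,\alpha}$ Riemannian $n$-manifold without boundary
and with curvature between $-C(n)$ and $C(n)$.
In particular, the metric tensor of $X$ is as regular at the boundary as in the interior.
We do not optimise $C(n)$, and we do not claim that the original curvature bounds are preserved.

The natural candidate for an extension is the collar metric $g_{0}=dt^{2}+|(1+tS)\,\cdot\,|^{2}$.
Its curvature contains derivatives of the curvature of $M$ and is not controlled by \eqref{class}.
However, the pull-back of the Levi-Civita connection under the normal projection
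is a metric connection for $g_{0}$ whose curvature and torsion satisfy
$$|R|\leq C,\qquad|T|\leq Ct.$$
It follows that $g_{0}$ is $O(t^{2})$-close to a flat metric on balls of radius comparable to $t$.
Two derivatives of a cut-off function on such a ball cost a factor $t^{-2}$.
Hence an average of these flat metrics has bounded curvature,
provided that the second derivatives of the transition maps are small. Harmonic charts have this property.

For the theory without boundary see \cite{Ni,BN} and the more recent papers \cite{KL,FIKLN}.
In the presence of a boundary, $X$ is known to be a topological manifold with boundary
whose interior is convex \cite{Pl,BN,KKK}.
To our knowledge, neither the regularity of the metric at the boundary
nor its extension with bounded curvature was known.
The closest predecessors of \eqref{ext} are Perelman's doubling theorem \cite{Per}
and Wong's extension procedure \cite{Wo1}. Both are non-smooth gluings which retain only a lower curvature bound.
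The first needs a convex boundary and the second a two-sided bound on $S$.
A smooth extension of uniform size for the class \eqref{class} is introduced as a hypothesis in \cite{Wo2}.
Extensions under bounded geometry of higher order are constructed in \cite{Mu},
and extensions under sign conditions on the curvature in \cite{PV,WZ}.
The compactness theorems \cite{Ko,AKKLT,Kn} bound either $S$ or the mean curvature from above,
which our Corollary \ref{cor:finite} does not.
For limits under lower bounds on the curvatures of $M$ and $\p M$ see \cite{YZ}.

Several of our tools have a long history. The shrinking scale is Whitney's \cite{Wh}.
Connections with small torsion were used by Ruh \cite{Ru}, and harmonic charts with estimates by Jost and Karcher \cite{JK}.
Averaging over non-injective charts appears in \cite{CG,PWY},
and the gluing of flat metrics to one of bounded curvature in \cite{FIKLN}.

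\section{Extensions with Bounded Curvature I}

In all that follows $n\geq2$, and $C$, $c$ denote positive constants depending only on $n$.
The manifolds $M$ and $N$ are connected and $n$-dimensional.
Their metrics are smooth unless a regularity is specified, and \emph{complete} means complete as a metric space.

\subsection{Notations and Preliminaries}

We write $B(p,s)$ for metric balls, $B_{s}$ for Euclidean balls about the origin,
and $I$ for the Euclidean metric. The \emph{shape operator} of a boundary is $S:=\nabla\nu$,
where $\nu$ is the outer unit normal. Thus a Euclidean ball has $S>0$.
A subset of a length space is \emph{convex} if any two of its points
are joined by a shortest path of the ambient space lying in the subset.
The coordinate formulas that we use are collected in Lemma \ref{lem:formulas}.

We need the Cheeger--Gromov compactness theorem in the following form.

\begin{lem}[{\cite{CGT,GW2,Pe}, cf.~\cite{BN}}]\label{lem:CG}
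Let $(N_{j},G_{j},o_{j})$ be complete pointed manifolds without boundary
with $|\sec|\leq K$ and $\vol B(o_{j},1)\geq v>0$.
Then a subsequence converges in the pointed $C^{1,\alpha}$ sense, for all $\alpha<1$,
to a complete $n$-manifold $(N,G)$ without boundary.
The metric $G$ belongs to $W^{2,q}_{\mathrm{loc}}$ for all $q<\infty$
and has curvature between $-K$ and $K$ in the sense of Alexandrov.
If the diameters are bounded, then the injectivity radii are bounded below, $N$ is closed,
and the convergence is realised by diffeomorphisms $N\to N_{j}$.
\end{lem}

\subsection{Metric Connections}\label{sec:conn}

Let $E$ be a Euclidean vector bundle over $N$ with a metric connection $D$,
and let $\theta:TN\to E$ be a bundle isomorphism, regarded as an $E$-valued $1$-form.
Then $g_{0}:=|\theta|^{2}$ is a Riemannian metric, and $\nabla:=\theta^{-1}D\theta$
is a metric connection for $g_{0}$. Its torsion and curvature are
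$$T=\theta^{-1}d^{D}\theta,\qquad R=\theta^{-1}R^{D}\theta.$$
On an open set where $T=0$, $\nabla$ is the Levi-Civita connection and $R=\Rm(g_{0})$.
The geodesics of any metric connection have constant speed.
Hence they exist for all times if $g_{0}$ is complete and $\p N=\emptyset$.

\subsection{A Collar with Small Torsion}

Let $M$ have non-empty boundary. We form
$$N:=M\cup\big(\p M\times[0,2]\big)\cup M',\qquad A:=M\cup M',$$
attaching $M$ at $t=0$ and its copy $M'$ at $t=2$.
The \emph{reflection} $J:N\to N$ exchanges $M$ and $M'$ and maps $(p,t)$ to $(p,2-t)$.
The \emph{retraction} $P:N\to M$ equals the identity on $M$, equals $J$ on $M'$, and maps $(p,t)$ to $p$.

\begin{lem}[collar with small torsion]\label{lem:collar}
Let $(M,g)$ be complete with $|\sec|\leq1$ and $S>-\lambda$ for some $\lambda\in[0,1]$.
Then $N$ carries a complete metric $g_{0}$ and a metric connection $\nabla$ such that:
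\begin{itemize}
\item[\bf(i)]
$g_{0}=g$ on $M$, $g_{0}=dt^{2}+h_{t}$ on the collar with metrics $h_t$ on $\p M$,
and $J$ preserves $g_{0}$ and $\nabla$.
\item[\bf(ii)]
$T$ vanishes near $A$, and $|R|\leq C$ and $|T|\leq C\dist(\,\cdot\,,A)$ hold on $N$.
\item[\bf(iii)]
$P:(N,g_{0})\to(M,g)$ is $(1+\lambda)$-Lipschitz.
\end{itemize}
\end{lem}

\begin{proof}
Extend $(M,g)$ in any smooth way to a manifold $(\widehat M,g)$ without boundary.
Let $(p,s)$ be Fermi coordinates near $\p M$, with $s>0$ outside $M$.
They define the smooth structure of $N$ near $t=0$ and, by reflection, near $t=2$.
Let $S$ also denote the shape operator of the level sets of $s$,
and let $|v|_{s}$ be the norm of $v\in T_{p}\p M$ at level $s$.
Choose a smooth function $\ell:\p M\to(0,1/100]$ with $|d\ell|\leq1$ such that for $0\leq s\leq2\ell(p)$
the coordinates are defined, $|\sec|\leq2$, and $S>-\lambda$.
A locally finite sum of bump functions with small coefficients will do.
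In this region $|v|_{0}\leq e^{\lambda s}|v|_{s}$.

Fix a smooth $b:\R\to\R$ with $0\leq b'\leq1$, $b(u)=u$ for $u\leq1/2$, and $b(u)=1$ for $u\geq2$.
On $\p M\times[0,1]$ we put
$$\sigma(p,t):=\ell(p)\,b\big(t/\ell(p)\big),\qquad\psi(t):=b(8t)/8,\qquad\tau:=\psi-\sigma.$$
Then $0\leq\sigma\leq\ell$, $0\leq\p_{t}\sigma\leq1$, $|d_{p}\sigma|\leq2$, and $0\leq\tau\leq\min\{t,1/8\}$.
For $t\leq\ell/2$ we have $\sigma=\psi=t$. For $t\geq1/16$ we have $\sigma=\ell$ and $\tau\geq1/20$.

\emph{The metric.}
Define $\pi:\p M\times[0,1]\to\widehat M$ by $\pi(p,t):=(p,\sigma(p,t))$.
Let $E:=\pi^{*}T\widehat M$ carry the pull-back $D$ of the Levi-Civita connection.
Let $\nu$ be the section of $E$ given by $\p_{s}$, and put $\Sigma:=D\nu$. Then
$$d^{D}d\pi=0,\qquad d^{D}\Sigma=R^{D}\nu,\qquad R^{D}=\pi^{*}\Rm(g).$$
For $\xi=v+dt(\xi)\p_{t}$ with $v\in T_{p}\p M$ we have $d\pi(\xi)=v+d\sigma(\xi)\nu$
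and $\Sigma(\xi)=Sv$, with $S$ taken at $\pi(p,t)$. We set
\begin{equation}\label{theta}
\theta:=d\pi+D(\tau\nu)+(1-\psi')\,dt\otimes\nu,\qquad\text{so that}\qquad
\theta(\xi)=(1+\tau S)v+dt(\xi)\nu.
\end{equation}
As $S>-1$ and $\tau\leq1/8$, $\theta$ is an isomorphism. Let $g_{0}:=|\theta|^{2}$,
and let $|\xi|$ denote the $g_{0}$-norm. Then $|v|_{\sigma}\leq(1-\lambda/8)^{-1}|\xi|$, and hence
\begin{equation}\label{retr}
|v|_{0}\leq e^{\lambda/100}(1-\lambda/8)^{-1}|\xi|\leq(1+\lambda)|\xi|.
\end{equation}
It follows that $|d\pi|\leq C$ and therefore $|R^{D}|\leq C$.
For $\tau\geq1/20$ and $k>-1$ we have $|k/(1+\tau k)|\leq20$.
Applying this to the eigenvalues of $S$ gives
\begin{equation}\label{Sigma}
|\Sigma(\xi)|\leq20|\xi|\qquad\text{for }t\geq1/16.
\end{equation}
Differentiating \eqref{theta} yields
$$d^{D}\theta=\tau R^{D}\nu-(1-\psi')\,dt\wedge\Sigma.$$
The last term vanishes for $t\leq1/16$. Thus $|d^{D}\theta|\leq Ct$ by \eqref{Sigma}.

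\emph{The connection.}
For $e,e',w\in E$ write $(e\curlywedge e')w:=\langle w,e'\rangle e-\langle w,e\rangle e'$.
The $1$-form $K(\xi):=\Sigma(\xi)\curlywedge\nu$ takes skew-symmetric values and satisfies $K\nu=\Sigma$ and
$$d^{D}K(\xi,\xi')=\big(R^{D}(\xi,\xi')\nu\big)\curlywedge\nu-2\,\Sigma(\xi)\curlywedge\Sigma(\xi').$$
By \eqref{Sigma}, $|K|+|d^{D}K|\leq C$ for $t\geq1/4$.
Fix a smooth $\mu(t)$ with $\mu=0$ for $t\leq1/4$ and $\mu=1$ for $t\geq1/2$.
The metric connection $D':=D-\mu K$ satisfies
$$R^{D'}=R^{D}-d\mu\wedge K-\mu\,d^{D}K+\mu^{2}K\wedge K,\qquad
d^{D'}\theta=d^{D}\theta-\mu K\wedge\theta.$$
So $\nabla:=\theta^{-1}D'\theta$ has $|R|\leq C$ and $|T|\leq Ct$.

\emph{The two ends.}
For $t<\ell/2$ the maps $\pi$ and $\theta$ are identities.
Hence $g_{0}$ and $\nabla$ are smoothly continued by $g$ and its Levi-Civita connection on $M$.
For $t\geq1/2$ the objects $\pi$, $\tau$, and $K$ do not depend on $t$, and $D'\nu=0$.
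By \eqref{theta}, $(g_{0},\nabla)$ is there the product of a metric with metric connection
on $\p M$ and the standard interval. It therefore extends smoothly to $N$ by reflection.

This proves (i). Assertion (ii) follows since $\dist((p,t),A)=\min\{t,2-t\}$, and \eqref{retr} gives (iii).
Finally, $P$ is Lipschitz and proper, so $g_{0}$ is complete.
\end{proof}

\section{Extensions with Bounded Curvature II}

\subsection{Removing the Torsion}

In this subsection $(N,g_{0})$ is any complete manifold without boundary,
and $\nabla$ is a metric connection with curvature $R$ and torsion $T$.

\subsubsection{Small Balls}

For $p\in N$ let $\Phi_{p}:T_{p}N\to N$ be the exponential map of $\nabla$.
Parallel transport along the rays from the origin identifies $\Phi_{p}^{*}TN$
with the trivial bundle with fibre $T_{p}N$.
In this trivialisation $d\Phi_{p}$ becomes a $T_{p}N$-valued $1$-form $\theta_{p}$,
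and the pull-back of $\nabla$ becomes $d+\omega_{p}$.
We put $\gamma_{p}:=\Phi_{p}^{*}g_{0}=|\theta_{p}|^{2}$.
In the next lemma we drop the index $p$ and identify $T_{p}N$ isometrically with $\R^{n}$, with coordinates $x$.

\begin{lem}[almost flat charts]\label{lem:chart}
There is $\eps_{0}(n)>0$ such that the following holds
if $|R|,|T|\leq\eps\leq\eps_{0}$ on $B(p,10)$.
\begin{itemize}
\item[\bf(i)]
$|\theta-dx|+|\omega|+|d\theta|\leq C\eps$ on $B_{10}$.
In particular, $\Phi$ is a local diffeomorphism there.
\item[\bf(ii)]
Let $y:B_{8}\to\R^{n}$ solve $\Delta_{\gamma}y=0$ with $y=x$ on $\p B_{8}$.
Then $|y-x|+|dy-\theta|\leq C\eps$ on $B_{6}$.
In particular, $y$ is a chart on $B_{6}$ whose image contains $B_{5}$.
\item[\bf(iii)]
In the chart $y$ we have $\|\gamma-I\|_{W^{1,4n}(B_{5})}\leq C\eps$.
\item[\bf(iv)]
If $T=0$ on $B(p,10)$, then $|\p\gamma|\leq C\eps$ on $y(B_{4})$ in the chart $y$.
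\end{itemize}
\end{lem}

\begin{proof}
Let $v,w$ be unit vectors, and put $V(s):=\theta_{sv}(sw)$ and $Z(s):=\omega_{sv}(sw)$.
We have $\theta_{x}(x)=x$ and $\omega_{x}(x)=0$. Hence the structure equations give
$$V'=w+Zv+(\Phi^{*}T)(v,sw),\qquad Z'=(\Phi^{*}R)(v,sw),\qquad V(0)=0,\quad Z(0)=0.$$
The terms with $T$ and $R$ are bounded by $C\eps|V|$.
Gronwall's inequality yields $|V|\leq Cs$ for $s<10$.
Integrating again, we get $|Z|+|V-sw|\leq C\eps s^{2}$.
This bounds $\theta-dx$ and $\omega$. Since $d\theta=\Phi^{*}T-\omega\wedge\theta$, (i) follows.

Let $e_{1},\dots,e_{n}$ be the frame dual to $\theta$. By (i) and Lemma \ref{lem:formulas},
the coefficients of $e_{i}-\p_{i}$, of $[e_{i},e_{j}]$, and the functions $\dv_{\gamma}e_{i}$ are $O(\eps)$.
Fix $k$, and put $\beta_{i}:=e_{i}(y^{k})-\delta_{ik}$.
Testing the equation for $y^{k}$ with $y^{k}-x^{k}$ and using $|\gamma-I|\leq C\eps$, we obtain
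\begin{equation}\label{energy}
\|y^{k}-x^{k}\|_{H^{1}(B_{8})}+\|\beta\|_{L^{2}(B_{8})}\leq C\eps.
\end{equation}
Moreover,
$$e_{i}\beta_{j}-e_{j}\beta_{i}=[e_{i},e_{j}]y^{k},\qquad
\sum_{i}e_{i}\beta_{i}=-\sum_{i}(\dv_{\gamma}e_{i})\,e_{i}(y^{k}).$$
Regard $\beta=(\beta_{1},\dots,\beta_{n})$ as a Euclidean vector field in the coordinates $x$. These identities give
$$|\curl\beta|+|\dv\beta|\leq C\eps\big(|\p\beta|+|\beta|+1\big).$$
Let $\zeta\in C_{c}^{\infty}(B_{8})$ and $2\leq q\leq4n$. By the Calder\'on--Zygmund inequality,
$$\|\p(\zeta\beta)\|_{L^{q}}\leq C\|\curl(\zeta\beta)\|_{L^{q}}+C\|\dv(\zeta\beta)\|_{L^{q}}
\leq C\eps\|\p(\zeta\beta)\|_{L^{q}}+C_{\zeta}\big(\eps+\|\beta\|_{L^{q}(\supp\zeta)}\big).$$
As $\beta$ is smooth, the first term on the right can be absorbed if $\eps_{0}$ is small.
We start from \eqref{energy} and alternate this estimate with Sobolev's embedding on shrinking balls.
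After a number of steps depending only on $n$ we reach $\|\beta\|_{W^{1,4n}(B_{6})}\leq C\eps$.
Hence $|\beta|\leq C\eps$ on $B_{6}$, which together with \eqref{energy} proves (ii).

The inverse metric in the chart $y$ is $\gamma^{kl}=\sum_{i}e_{i}(y^{k})e_{i}(y^{l})$.
As a function of $x$ it is $C\eps$-close to $\delta_{kl}$ in $W^{1,4n}(B_{6})$.
The bi-Lipschitz change of variables from $x$ to $y$ preserves this, and (iii) follows.

If $T=0$, then $|\Ric(\gamma)|\leq C\eps$.
By (iii) and Lemma \ref{lem:formulas}, $\gamma^{ij}\p_{i}\p_{j}\gamma_{kl}$ is bounded by $C\eps$ in $L^{2n}(B_{5})$,
and the coefficients $\gamma^{ij}$ are bounded in $C^{1/2}$.
The interior estimate \cite[Theorem 9.11]{GT} gives $\|\gamma-I\|_{W^{2,2n}(B_{9/2})}\leq C\eps$.
Sobolev's embedding proves (iv).
\end{proof}

\subsubsection{General Complete Manifolds}

\begin{theo}[removing the torsion]\label{theo:torsion}
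Let $A\subset N$ be closed and non-empty, and let $\Lambda\geq1$. Suppose that $T$ vanishes near $A$ and that
$$|R|\leq\Lambda,\qquad|T|\leq\Lambda\min\{1,\dist(\,\cdot\,,A)\}.$$
Then there is a smooth metric $G$ on $N$ with
$$G=g_{0}\text{ on }A,\qquad g_{0}\leq G\leq2g_{0},\qquad|\sec_{G}|\leq C(n,\Lambda).$$
It is invariant under every isometry of $g_{0}$ that preserves $\nabla$ and $A$.
\end{theo}

\begin{proof}
If $T=0$ everywhere, take $G=g_{0}$. Otherwise let $\kappa\leq1/100$ be a small positive constant
depending only on $n$ and $\Lambda$, and define
$$r(p):=\kappa\min\big\{1,\dist(p,A)+\dist(p,\supp T)\big\},\qquad
\eps(p):=2\Lambda r(p)^{2}/\kappa\leq2\Lambda\kappa.$$
The function $r$ is positive and $1/50$-Lipschitz. Consequently,
\begin{equation}\label{slow}
\dist(p,x)\leq4r(p)\qquad\Longrightarrow\qquad0.9\,r(x)\leq r(p)\leq1.1\,r(x).
\end{equation}

\emph{Local metrics.}
On $B(p,10r(p))$ we have $|T|\leq\Lambda\big(r(p)/\kappa+10r(p)\big)\leq2\Lambda r(p)/\kappa$.
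So Lemma \ref{lem:chart} applies to the metric $r(p)^{-2}g_{0}$ with $\eps=\eps(p)$.
Put $B_{p}(s):=\{v\in T_{p}N:|v|<s\,r(p)\}$,
and let $y_{p}:B_{p}(8)\to T_{p}N$ be the $\gamma_{p}$-harmonic map equal to the identity on the boundary.
On $B_{p}(6)$ we define
$$h_{p}:=\begin{cases}
\gamma_{p}&\text{if }T=0\text{ on }B(p,10r(p)),\\
\big(1+C_{1}\eps(p)\big)|dy_{p}|^{2}&\text{otherwise},
\end{cases}
\qquad\chi_{p}:=\eta\big(|y_{p}|^{2}/r(p)^{2}\big).$$
Here $\eta:\R\to[0,1]$ is a fixed smooth function with $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[4,\infty)$.
By Lemma \ref{lem:chart} (ii) we can choose $C_{1}(n)$ such that
\begin{equation}\label{order}
\gamma_{p}\leq h_{p}\leq\big(1+C\eps(p)\big)\gamma_{p}.
\end{equation}
Also, $\chi_{p}=1$ on $B_{p}(1/2)$, and $\chi_{p}$ has compact support in $B_{p}(3)$.

\emph{The average.}
A compactly supported tensor field can be pushed forward under a local diffeomorphism
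by summing over the preimages. Restricting $\Phi_{p}$ to $B_{p}(6)$, we set
\begin{equation}\label{average}
W:=\int_{N}(\Phi_{p})_{*}\chi_{p}\;d\vol(p),\qquad
G:=\frac{1}{W}\int_{N}(\Phi_{p})_{*}(\chi_{p}h_{p})\;d\vol(p).
\end{equation}
The maps $\Phi_{p}$ and $y_{p}$, with all their derivatives, depend continuously on $p$,
and the second case in the definition of $h_{p}$ occurs on an open set.
So the integrands are measurable in $p$. They are smooth fields supported in $B(p,3r(p))$,
and each of their derivatives is bounded locally uniformly in $p$.
Hence both integrals are smooth and may be differentiated under the integral sign.

Fix $x\in N$. Let $\mathcal A$ be the set of pairs $a=(p,v)$ with $v\in B_{p}(3)$ and $\Phi_{p}(v)=x$.
We equip $\mathcal A$ with the measure $da$ given by summation over $v$ and integration over $p$.
In the next three steps we rescale $g_{0}$ so that $r(x)=1$, and we write $\eps$ for the number $\eps(x)$.
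By \eqref{slow}, $0.9\leq r(p)\leq1.1$ and $\eps(p)\leq2\eps$ for all $(p,v)\in\mathcal A$.

\emph{Total mass.}
Reversing geodesics gives a norm-preserving bijection between $\Phi_{p}^{-1}(x)$ and $\Phi_{x}^{-1}(p)$.
Thus $\mathcal A$ corresponds to a subset of $B_{x}(4)$,
and by the area formula $da$ corresponds to the volume measure of $\gamma_{x}$.
The subset contains $B_{x}(1/4)$, and $\chi_{p}(v)=1$ for the corresponding pairs. Therefore
\begin{equation}\label{mass}
c\leq W(x)\leq\int_{\mathcal A}da\leq C.
\end{equation}
In particular, $G$ is well defined. Note that no injectivity radius enters \eqref{mass}.

\emph{Transition maps.}
Let $a=(p,v)\in\mathcal A$. We lift the geodesics issuing from $x$ through $\Phi_{p}$, starting at $v$.
This gives a smooth map
$$\Psi:B_{x}(1/2)\to B_{p}(4),\qquad\Psi(0)=v,\qquad\Phi_{p}\circ\Psi=\Phi_{x}.$$
Indeed, the lifts have Euclidean length at most $(1+C\eps)/2<r(p)$, so they stay in $B_{p}(4)$.
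The map $\Psi$ is a local isometry from $\gamma_{x}$ to $\gamma_{p}$.
The two radial trivialisations of $\Phi_{x}^{*}TN$ differ by a field $U$ of linear isometries $T_{x}N\to T_{p}N$, and
$$\Psi^{*}\theta_{p}=U\theta_{x},\qquad dU=U\omega_{x}-(\Psi^{*}\omega_{p})U.$$
By Lemma \ref{lem:chart} (i), $|U-U(0)|\leq C\eps$.
The map $Y:=y_{p}\circ\Psi\circ y_{x}^{-1}$ is defined on the ball of radius $1/4$ about $z:=y_{x}(0)$,
and Lemma \ref{lem:chart} (ii) gives $|dY-U(0)|\leq C\eps$ there.
So $Y$ differs from an affine map $Y_{0}$ by at most $C\eps$.
The components of $Y-Y_{0}$ are $\gamma_{x}$-harmonic, that is, they solve $\gamma_{x}^{ij}\p_{i}\p_{j}u=0$.
The coefficients are bounded in $C^{1/2}$ by Lemma \ref{lem:chart} (iii).
Schauder's estimate \cite[Corollary 6.3]{GT} now yields
\begin{equation}\label{trans}
|dY(z)-U(0)|+|\p^{2}Y(z)|\leq C\eps.
\end{equation}

\emph{Curvature.}
In the chart $y_{p}$ we have $|h_{p}-I|+|\p h_{p}|+|\Rm(h_{p})|\leq C\eps$ on the image of $B_{p}(4)$.
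In the first case of the definition this follows from Lemma \ref{lem:chart} (iii), (iv).
In the second case $h_{p}$ has constant coefficients.
From now on we compute in the chart $y_{x}$, which we regard as a chart of $N$ near $x$,
and we evaluate at $z$. By \eqref{trans}, the fields $h_{a}:=\Psi^{*}h_{p}$ and $\chi_{a}:=\chi_{p}\circ\Psi$ satisfy
\begin{equation}\label{jets}
|h_{a}-I|+|\p h_{a}|+|\Rm(h_{a})|\leq C\eps,\qquad
|\chi_{a}|+|\p\chi_{a}|+|\p^{2}\chi_{a}|\leq C.
\end{equation}
Let $L$ be the constant coefficient operator from Lemma \ref{lem:formulas} (i).
Then \eqref{jets} implies $|Lh_{a}|\leq C\eps$.
By \eqref{average}, the following identities hold at $z$, together with their derivatives:
$$W=\int_{\mathcal A}\chi_{a}\,da,\qquad G-I=\int_{\mathcal A}\frac{\chi_{a}}{W}\,(h_{a}-I)\,da.$$
By \eqref{mass} and \eqref{jets}, the functions $\chi_{a}/W$ and their first two derivatives are bounded by $C$.
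The product rule gives
$$|G-I|+|\p G|\leq C\eps,\qquad
\Big|LG-\int_{\mathcal A}\frac{\chi_{a}}{W}\,Lh_{a}\,da\Big|\leq C\eps.$$
Hence $|\Rm(G)|\leq C\eps$ at $x$ by Lemma \ref{lem:formulas} (i).
Undoing the rescaling, we obtain
$$|\sec_{G}|(x)\leq C\eps(x)/r(x)^{2}=2C\Lambda/\kappa.$$

\emph{The remaining assertions.}
For small $\kappa$, \eqref{order} gives $g_{0}\leq G\leq2g_{0}$.
If $x\in A$, then $\dist(x,\supp T)\geq100r(x)$.
For $(p,v)\in\mathcal A$ we have $B(p,10r(p))\subset B(x,15r(x))$, so $h_{p}=\gamma_{p}$.
Hence $G=g_{0}$ at $x$.
Finally, the construction involves only $g_{0}$, $\nabla$, $A$, fixed constants, and $\eta$. This proves the invariance.
\end{proof}

\subsection{Doubles, Compactness, and Finiteness}

We return to the double $N$, the reflection $J$, and the retraction $P$ of Lemma \ref{lem:collar}.

\begin{theo}[doubles with bounded curvature]\label{theo:double}
Let $(M,g)$ be a complete manifold with non-empty boundary,
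$|\sec|\leq1$, and $S>-\lambda$ for some $\lambda\in[0,1]$.
Then $N$ carries a complete smooth metric $G$ such that:
\begin{itemize}
\item[\bf(i)]
$G=g$ on $M$, and $|\sec_{G}|\leq C(n)$ on $N$.
\item[\bf(ii)]
$J$ is an isometry. In particular, $\p M\times\{1\}$ is totally geodesic.
\item[\bf(iii)]
$\dist_{G}(M,M')\geq2$, and the segments $\{p\}\times[0,2]$ have length at most $3$.
\item[\bf(iv)]
$P:(N,G)\to(M,g)$ is $(1+\lambda)$-Lipschitz.
\end{itemize}
\end{theo}

\begin{cor}[compactness and finiteness]\label{cor:finite}
Let $\mathcal M(n,D,v)$ be the class of compact manifolds with non-empty boundary
satisfying \eqref{class}, $\diam\leq D$, and $\vol\geq v>0$.
\begin{itemize}
\item[\bf(i)]
Every sequence $(M_{j},g_{j})$ in this class has a subsequence with the following property.
The $M_{j}$ embed as domains in one closed $n$-manifold,
and the $g_{j}$ extend to metrics on it which have $|\sec|\leq C(n)$
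and converge in $C^{1,\alpha}$ to a Riemannian metric for all $\alpha<1$.
\item[\bf(ii)]
The class contains only finitely many diffeomorphism types.
\end{itemize}
\end{cor}

\begin{proof}[Proof of Theorem \ref{theo:double} and Corollary \ref{cor:finite}]
By Lemma \ref{lem:collar}, Theorem \ref{theo:torsion} applies with $A=M\cup M'$ and $\Lambda=\Lambda(n)$.
It gives (i) and (ii) of the theorem.
Completeness, (iii), and (iv) follow from $g_{0}\leq G\leq2g_{0}$.

The doubles $(N_{j},G_{j})$ of a sequence in $\mathcal M(n,D,v)$ are closed,
have volume at least $v$, and have diameter at most $2D+6$.
By volume comparison, Lemma \ref{lem:CG} applies. This proves (i) of the corollary.

For (ii) it suffices to find two diffeomorphic members in any such sequence.
We may regard the $G_{j}$ as metrics on one closed manifold which converge in $C^{1}$.
The reflections $J_{j}$ preserve the Levi-Civita connections of the $G_{j}$,
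so they are bounded in $C^{2}$. After passing to a subsequence they converge in $C^{1}$,
and then $J_{i}J_{j}\to\id$ in $C^{1}$ as $i,j\to\infty$.
Following \cite{GK}, let $H(x)$ be the $G_{i}$-midpoint of $x$ and $J_{i}J_{j}x$.
The curvature and the Christoffel symbols of $G_{i}$ are uniformly bounded,
and its injectivity radius is bounded below.
So the Jacobi equation shows that $H\to\id$ in $C^{1}$, and $H$ is a diffeomorphism for large $i,j$.
As $J_{i}$ is an isometric involution for $G_{i}$, we have $HJ_{j}=J_{i}H$.
Thus $H$ maps each of the two halves bounded by the fixed set of $J_{j}$ onto such a half for $J_{i}$.
These halves are diffeomorphic to $M_{j}$ and $M_{i}$, respectively.
\end{proof}

\begin{rem}[a lower bound on $S$ is necessary]
Let $M$ be the annulus $1\leq r\leq2$ in a flat two-dimensional cone whose angle is an irrational multiple of $\pi$.
Suppose that all rescaled annuli $\eps M$, $0<\eps\leq1$, were domains in complete surfaces without boundary with $|\sec|\leq K$.
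Scale back and let $\eps\to0$. By Lemma \ref{lem:CG}, the interior of $M$ would map
by a local isometry to a complete flat surface.
This is impossible, since such surfaces have finite holonomy groups.
\end{rem}

\subsection{Alexandrov Spaces}

Let $(X,d)$ be a complete length space of Hausdorff dimension $n$
whose curvature lies between $-1$ and $1$ in the sense of Alexandrov.
Such a space is proper and geodesic \cite{BGP}.
For a function $F$ and a continuous function $k$ we write $F''\leq k$
if this inequality holds distributionally along all unit speed shortest paths.
We use the following known facts.

\begin{lem}[structure of the interior]\label{lem:known}
\mbox{}
\begin{itemize}
\item[\bf(i)]
$X$ is a topological $n$-manifold with boundary, and $\p X$ is its boundary as an Alexandrov space.
The interior $X^{\circ}$ contains all shortest paths between its points
\cite{Pl,BN,KKK}, cf.~\cite[Section 1.2]{KL}.
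\item[\bf(ii)]
$X^{\circ}$ has a smooth structure in which $d$ is induced by a metric $g$
of class $W^{2,q}_{\mathrm{loc}}$ for all $q<\infty$,
with $|\sec_{g}|\leq1$ almost everywhere \cite{Ni}, \cite[Sections 14, 15]{BN}.
\item[\bf(iii)]
For $o\in X$ the function $f=\cosh d(o,\,\cdot\,)$ satisfies $f''\leq f$ \cite{BGP,Pet}.
If $\p X\neq\emptyset$, the same holds on $X^{\circ}$ for $f=\sinh\dist(\,\cdot\,,\p X)$
\cite[Theorem 3.3.1]{Pet}, cf.~\cite{Per,AB}.
\end{itemize}
\end{lem}

In particular, $g$ is $C^{1}$. So the shortest paths in $X^{\circ}$, parametrised with constant speed,
are $C^{2}$ solutions of the geodesic equation.

\subsubsection{Approximation from Inside}

The next lemma adapts the smoothing methods of Richberg \cite{Ri}, Greene and Wu \cite{GW1},
and Nikolaev \cite[Section 15]{BN}.

\begin{lem}[smoothing]\label{lem:smooth}
\mbox{}
\begin{itemize}
\item[\bf(i)]
Let $F:X^{\circ}\to\R$ be locally Lipschitz with $F''\leq k$, and let $e>0$ be continuous on $X^{\circ}$.
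Then there is a smooth $\wt F$ with $|\wt F-F|<e$ and $\Hess_{g}\wt F<(k+e)g$.
\item[\bf(ii)]
Every neighbourhood of $g$ in the fine $C^{1}$ topology on $X^{\circ}$
contains a smooth metric $\wt g$ with $|\sec_{\wt g}|\leq2$.
\end{itemize}
\end{lem}

\begin{proof}
Around $x_{0}\in X^{\circ}$ choose coordinates in which $g(x_{0})=I$ and the Christoffel symbols vanish at $x_{0}$.
Let $o(1)$ denote quantities that tend to zero as the neighbourhood of $x_{0}$ shrinks.
By the geodesic equation, the shortest path from $x-z$ to $x+z$ has length $(2+o(1))|z|$,
and its midpoint is $x+o(1)|z|^{2}$. As $F$ is Lipschitz near $x_{0}$,
$$F(x+z)+F(x-z)-2F(x)\leq\big(k(x_{0})+o(1)\big)|z|^{2}.$$
Mollification preserves this inequality and the Lipschitz constant.
So near $x_{0}$, $F$ is a uniform limit of smooth functions with $\Hess_{g}\leq(k+e/2)g$.

Take a locally finite cover by relatively compact open sets $U_{i}$ with this property.
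Take $\zeta_{i}\in C_{c}^{\infty}(U_{i})$ with $0\leq\zeta_{i}\leq1$
such that the interiors of the sets $\{\zeta_{i}=1\}$ still cover $X^{\circ}$.
Choose $s_{i}>0$ with $5s_{i}<e$ and $12s_{i}|\Hess_{g}\zeta_{i}|<e$ on $U_{i}$,
and choose approximations $F_{i}$ as above with $|F_{i}-F|<s_{i}$.
Then $u_{i}:=F_{i}+3s_{i}(1-2\zeta_{i})$ satisfies $\Hess_{g}u_{i}<(k+e)g$. Define
$$\wt F(x):=\int\min_{i:\,x\in U_{i}}\big(u_{i}(x)+s_{i}t_{i}\big)\prod_{i:\,x\in U_{i}}\rho(t_{i})\,dt_{i},$$
where $\rho$ is a smooth probability density supported in $[-1,1]$. Clearly $|\wt F-F|<e$.
The term $u_{i}+s_{i}t_{i}$ is greater than $F$ where $\zeta_{i}=0$ and less than $F$ where $\zeta_{i}=1$.
So the index $i$ never attains the minimum near $\p U_{i}$.
Locally, $\wt F$ is therefore a smooth concave function of finitely many $u_{i}$,
whose partial derivatives are non-negative and sum to $1$. This proves (i).

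For (ii) let $(\varphi_{i})$ be a locally finite partition of unity with compact supports in charts.
Let $g_{i}$ be a mollification of $g$ in the $i$-th chart, and put $\wt g:=\sum_{i}\varphi_{i}g_{i}$.
As the $i$-th mollification radius tends to zero, $g_{i}\to g$ in $C^{1}$ on $\supp\varphi_{i}$.
By Lemma \ref{lem:formulas} (i), the difference between $\Rm(g_{i})$
and the mollification of $\Rm(g)$ tends to zero uniformly there.
So $|\sec_{g_{i}}|\leq3/2$ on $\supp\varphi_{i}$ for small radii.
The same formula shows that $\Rm(\wt g)-\sum_{i}\varphi_{i}\Rm(g_{i})$
is locally bounded by a constant times the $C^{1}$ norms of the relevant $g_{i}-g$.
Choosing the radii small enough proves (ii).
\end{proof}

\begin{lem}[almost convex exhaustion]\label{lem:exhaust}
Let $\p X\neq\emptyset$, $o\in X^{\circ}$, and $m:=\sinh\dist(o,\p X)$.
For $0<\eps\leq m/20$ there are a smooth domain $M_{\eps}\subset X^{\circ}$ with non-empty boundary
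and a complete smooth metric $g_{\eps}$ on $M_{\eps}$ such that:
\begin{itemize}
\item[\bf(i)]
$(1+\eps)^{-2}g\leq g_{\eps}\leq(1+\eps)^{2}g$, $|\sec_{g_{\eps}}|\leq2$, and $S>-8\eps/m$.
\item[\bf(ii)]
$M_{\eps}$ contains all points $x$ with $\sinh\dist(x,\p X)\geq2\eps$.
\item[\bf(iii)]
$M_{\eps}$ contains every shortest path from one of its points to $o$.
\end{itemize}
\end{lem}

\begin{proof}
Put $f:=\sinh\dist(\,\cdot\,,\p X)$ and $\phi:=\cosh^{-2}d(o,\,\cdot\,)$.
The function $u\mapsto u^{-2}$ is convex and decreasing,
so Lemma \ref{lem:known} (iii) gives $\phi''\geq-2\phi$.
Hence $F:=f-\eps\phi$ satisfies $F''\leq F+3\eps\phi$.
Lemma \ref{lem:smooth} (i) with $e=\eps\phi/2$ yields a smooth $\wt F$ with
\begin{equation}\label{Ftilde}
f-\tfrac32\eps\phi<\wt F<f-\tfrac12\eps\phi,\qquad\Hess_{g}\wt F<(\wt F+4\eps\phi)g.
\end{equation}
Let $M_{\eps}:=\{\wt F\geq0\}$. By \eqref{Ftilde} this set is closed in $X$ and satisfies (ii).
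It is not open in $X$, because $X$ is connected. So $\wt F$ has zeros.

Let $\wt F(x)=0$ and $l:=d(x,o)$. Let $u:[0,l]\to\R$ be the restriction of $\wt F$
to a unit speed shortest path from $x$ to $o$. Then $u(0)=0$ and $u''-u\leq4\eps\cosh^{-2}(l-s)$.
Multiplying by $\sinh(l-s)$ and integrating, we get
$$m-\tfrac32\eps\leq u(l)\leq u'(0)\sinh l+4\eps\int_{0}^{l}\frac{\sinh s}{\cosh^{2}s}\,ds
\leq u'(0)\sinh l+4\eps.$$
Therefore
$$|\nabla\wt F(x)|\geq u'(0)>\frac{m}{2\sinh l}\geq\frac{m}{2}\,\phi(x).$$
So $0$ is a regular value of $\wt F$. Since $u'(0)>0$ at every zero,
a shortest path to $o$ cannot leave $M_{\eps}$. This proves (iii), and $M_{\eps}$ is connected.
By \eqref{Ftilde}, the shape operator of $\p M_{\eps}$ with respect to $g$ satisfies
$$S=-\frac{\Hess_{g}\wt F}{|\nabla\wt F|}\Big|_{T\p M_{\eps}}>-\frac{4\eps\phi}{m\phi/2}=-\frac{8\eps}{m}.$$
This strict inequality is an open condition on $g$ in the fine $C^{1}$ topology.
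Lemma \ref{lem:smooth} (ii) now provides $g_{\eps}$ with (i).
It is complete because $M_{\eps}$ is closed in $X$.
\end{proof}

\subsubsection{Convex Embeddings}

\begin{theo}[convex embeddings]\label{theo:embed}
Let $X$ be a complete $n$-dimensional length space with curvature between $-1$ and $1$ in the sense of Alexandrov.
Then there is a complete Riemannian $n$-manifold $(N,G)$ without boundary such that:
\begin{itemize}
\item[\bf(i)]
$G$ is of class $W^{2,q}_{\mathrm{loc}}$ and $C^{1,\alpha}_{\mathrm{loc}}$ for all $q<\infty$ and $\alpha<1$,
and its curvature lies between $-C(n)$ and $C(n)$ in the sense of Alexandrov.
\item[\bf(ii)]
There is a distance-preserving map $\iota:X\to N$. Its image is closed and convex.
\item[\bf(iii)]
There is a $1$-Lipschitz map $P:N\to X$ with $P\circ\iota=\id_{X}$.
\item[\bf(iv)]
$N$ is closed if $X$ is compact.
\end{itemize}
\end{theo}

\begin{cor}[characterisation of spaces of bounded curvature]\label{cor:char}
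A complete finite-dimensional length space has curvature uniformly bounded above and below
if and only if it is isometric to a closed convex subset of a complete $C^{1,\alpha}$ Riemannian manifold
without boundary whose curvature is uniformly bounded above and below.
\end{cor}

\begin{proof}[Proof of Theorem \ref{theo:embed} and Corollary \ref{cor:char}]
If $\p X=\emptyset$, take $N=X$ and use Lemma \ref{lem:known} (ii).
Otherwise fix $o\in X^{\circ}$, and let $(M_{\eps},g_{\eps})$ be as in Lemma \ref{lem:exhaust}.
We apply Theorem \ref{theo:double} to $(M_{\eps},2g_{\eps})$ with $\lambda=8\eps/m$ and scale back.
This gives complete manifolds $N_{\eps}$ without boundary with $|\sec|\leq C$,
inclusions $\iota_{\eps}:M_{\eps}\to N_{\eps}$, and retractions $P_{\eps}:N_{\eps}\to M_{\eps}\subset X$.
As maps to $(X,d)$, the $P_{\eps}$ are $(1+8\eps/m)(1+\eps)$-Lipschitz.
Let $x,x'\in X^{\circ}$. A shortest path between them is a compact subset of $X^{\circ}$,
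so it lies in $M_{\eps}$ for small $\eps$. For such $\eps$,
\begin{equation}\label{short}
\dist(\iota_{\eps}x,\iota_{\eps}x')\leq(1+\eps)\,d(x,x').
\end{equation}

All $M_{\eps}$ contain a fixed ball about $o$.
Hence the unit balls about $\iota_{\eps}o$ have volume bounded below.
By Lemma \ref{lem:CG}, $(N_{\eps},\iota_{\eps}o)$ converges along a sequence $\eps\to0$
to a manifold $(N,G)$ satisfying (i).
By the Arzel\`a--Ascoli theorem we may assume that $P_{\eps}$ converges to a $1$-Lipschitz map $P:N\to X$.
By \eqref{short} and a diagonal argument we may also assume that $\iota_{\eps}$ converges
on a countable dense subset of $X^{\circ}$.
The limit is $1$-Lipschitz and extends to a map $\iota:X\to N$.
From $P_{\eps}\circ\iota_{\eps}=\id$ we get $P\circ\iota=\id_{X}$, and thus
$$d(x,x')=d(P\iota x,P\iota x')\leq\dist(\iota x,\iota x')\leq d(x,x').$$
As $X$ is complete and geodesic, $\iota(X)$ is closed and convex. This proves (ii) and (iii).
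If $X$ is compact, Lemma \ref{lem:exhaust} (iii) bounds the intrinsic diameter of $M_{\eps}$ by $2(1+\eps)\diam X$.
By Theorem \ref{theo:double} (iii) the diameters of the $N_{\eps}$ are bounded, and (iv) follows.

One implication of the corollary is the theorem after rescaling, the dimensions $0$ and $1$ being trivial.
The other holds because convex subsets inherit both triangle comparisons.
\end{proof}

\begin{rem}[local bounds]
Let $X$ be a locally compact, finite-dimensional length space whose curvature is only locally bounded above and below.
Its small closed balls are compact and convex, and Theorem \ref{theo:embed} applies to them after rescaling.
So every point of $X$, including every boundary point, has a neighbourhood
isometric to a convex subset of a closed $C^{1,\alpha}$ Riemannian manifold of bounded curvature.
\end{rem}

\appendix

\section{Elementary Formulas}

The following identities are standard. For (ii) see \cite{DK}.

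\begin{lem}[coordinate and frame formulas]\label{lem:formulas}
Let $h$ be a smooth Riemannian metric.
\begin{itemize}
\item[\bf(i)]
In any chart $\Rm(h)=Lh+Q(h,\p h)$, where
\begin{align*}
(Lh)_{ijkl}&=\tfrac12\big(\p_{j}\p_{k}h_{il}+\p_{i}\p_{l}h_{jk}-\p_{i}\p_{k}h_{jl}-\p_{j}\p_{l}h_{ik}\big),\\
Q_{ijkl}&=h_{ab}\big(\Gamma^{a}_{jk}\Gamma^{b}_{il}-\Gamma^{a}_{jl}\Gamma^{b}_{ik}\big).
\end{align*}
In particular, $L$ is linear with constant coefficients, and $Q$ is quadratic in $\p h$.
For metrics of class $W^{2,q}_{\mathrm{loc}}$, $q>n$, the formula holds almost everywhere.
\item[\bf(ii)]
In a harmonic chart $\Delta_{h}=h^{ij}\p_{i}\p_{j}$ and
$h^{ij}\p_{i}\p_{j}h_{kl}=-2\Ric_{kl}+Q'_{kl}(h,\p h)$, where $Q'$ is quadratic in $\p h$.
\item[\bf(iii)]
For an orthonormal frame $(e_{i})$ with dual frame $(\theta^{i})$,
$$[e_{i},e_{j}]=-\sum_{k}d\theta^{k}(e_{i},e_{j})e_{k},\qquad
\dv_{h}e_{i}=\sum_{j}d\theta^{j}(e_{i},e_{j}),\qquad
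\Delta_{h}u=\sum_{i}\big(e_{i}e_{i}u+(\dv_{h}e_{i})\,e_{i}u\big).$$
\item[\bf(iv)]
A metric connection with connection form $\omega$ in such a frame satisfies the structure equations
$$d\theta+\omega\wedge\theta=T,\qquad d\omega+\omega\wedge\omega=R.$$
\end{itemize}
\end{lem}

\end{document}
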